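# Determination of scale-invariant lower order coefficients from the local impedance boundary map in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Schrödinger systems at fixed energy on a smooth three-dimensional Riemannian manifold, with first order coefficients in $L^3$ and potential in $L^{3/2}$. We prove that impedance data on an arbitrary open part of the boundary determine the operator up to gauge. No smallness, symmetry, spectral or geometric condition is imposed. These exponents are scale invariant, and unique continuation fails below them. As corollaries, one boundary patch determines $L^3$ magnetic and Yang–Mills potentials up to gauge, and determines $W^{1,3}$ conductivities.

## 1. Introduction

Let $(M,g)$ be a smooth Riemannian manifold of dimension three, and let $D\Subset M$ be a connected Lipschitz domain. We study the equation
$$Pu=-\operatorname{div}(\nabla u+au)+b\cdot\nabla u+vu=0\quad\text{in }D,\tag{1.1}$$
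where $u$ takes values in $\mathbb C^n$, the coefficients are matrix valued, and
$$a,b\in L^3(D),\qquad v\in L^{3/2}(D).\tag{1.2}$$
The fixed energy is included in $v$. Taking $a=b$ gives potentials in $W^{-1,3}$. The equation is understood through the form
$$\mathcal Q(u,u')=\int\big(\nabla u'\cdot(\nabla u+au)+u'b\cdot\nabla u+u'vu\big),$$
where $u'$ is a row. This form also defines the transpose $P^t$ and the conormal derivative $\mathcal Nu$.

For $\alpha\in\mathbb R$ put $[u]_\alpha=\cos\alpha\,u|_{\partial D}-\sin\alpha\,\mathcal Nu$. For a nonempty open set $\Gamma\subset\partial D$, define
$$\mathcal C_{\alpha,\Gamma}(P)=\{(u|_\Gamma,\mathcal Nu|_\Gamma):\ u\in H^1(D),\ Pu=0,\ \operatorname{supp}[u]_\alpha\subset\Gamma\}.$$
If the impedance problem is uniquely solvable, this set is equivalent to the local impedance boundary map $[u]_\alpha\mapsto[u]_{\alpha-\pi/2}|_\Gamma$. For $\alpha=0$ this is the local Dirichlet-to-Neumann map.

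**Problem 1.1.** Determine $P$ from $\mathcal C_{\alpha,\Gamma}(P)$.

This is the local form of the problem of Gel'fand [7] and Calderón [2]. For full data in Euclidean space, uniqueness goes back to [16], [21]. Isaev and Novikov [11] used the impedance map to prove uniqueness and stability without a condition on the Dirichlet spectrum.

Rough coefficients have been studied mostly with full data. Haberman treated $W^{1,d}$ conductivities in dimensions $d=3,4$ [8], and small magnetic potentials in $W^{s,3}(\mathbb R^3)$, $s>0$ [9]. Bounded magnetic potentials were treated in [15], and $L^{d/2}$ potentials on admissible manifolds in [5].

Partial data results such as [12] restrict the position of the measurements. This restriction was removed in [17], [18], where smooth metrics, conductivities and rank-two unitary connections are recovered from any patch. Cârstea, Feizmohammadi, Krupchyk and Uhlmann [3] simplified the method and included smooth complex magnetic potentials. For a fixed metric and magnetic potential they allow bounded electric potentials, which gives $C^{1,1}$ conductivities; see [6]. Chen, Jiang, Liu and Tao [4] reached real $L^{d/2}$ potentials in the absence of first order terms.

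In the present paper we prove uniqueness for Problem 1.1 in the whole class (1.2). The results are stated in Section 2. Sections 3 and 4 contain the tools, Sections 5–7 prove a local theorem, and Section 8 completes the proofs.

## 2. Uniqueness results

A *gauge* is a matrix function $c$ with $c,c^{-1}\in W^{1,s}_{\rm loc}$ for all $s<3$. We write $P_1c=cP_2$ if $\mathcal Q_1(cu,u')=\mathcal Q_2(u,u'c)$ for all test functions. With $\beta_j=b_j-a_j$, this implies
$$2\nabla c=\beta_1c-c\beta_2.\tag{2.1}$$

### 2.1. Boundary data

**Theorem 2.1.** *Let $P_1,P_2$ satisfy (1.2), and let $\mathcal C_{\alpha,\Gamma}(P_1)=\mathcal C_{\alpha,\Gamma}(P_2)$ for some $\alpha$ and some nonempty open $\Gamma$. Extend the lower order coefficients by zero. Then there is a gauge $c$ on a neighbourhood of $D\cup\Gamma$, equal to $I$ outside $D$, such that $P_1c=cP_2$.*

**Corollary 2.1.** *Let $P_j=(\nabla+i\mathcal A_j)^*(\nabla+i\mathcal A_j)+v_j$, with Hermitian $\mathcal A_j\in L^3(D)$ and with $v_j\in L^{3/2}(D)$. If the local data agree, there is $c\in W^{1,3}(D;U(n))$ such that*
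$$c|_\Gamma=I,\qquad \mathcal A_2=c^{-1}\mathcal A_1c-ic^{-1}\nabla c,\qquad v_2=c^{-1}v_1c.$$

**Corollary 2.2.** *Let $D\subset\mathbb R^3$, and let $\gamma_1,\gamma_2\in W^{1,3}(D)$ be bounded above and below by positive constants. If the Dirichlet-to-Neumann maps of $\operatorname{div}\gamma_j\nabla$ agree on $\Gamma$ for inputs supported in $\Gamma$, then $\gamma_1=\gamma_2$.*

### 2.2. Interior data

A *Green operator* of $P$ is a continuous right inverse $G:L^2_c\to H^1_{\rm loc}$ whose transpose is such an inverse of $P^t$.

**Theorem 2.2.** *Let $M$ be connected, and let (1.2) hold locally for $P_1,P_2$. Suppose that $P_1=P_2$ on a ball $\Omega_0$, and that some Green operators $G_1,G_2$ have equal kernels on $\Omega_0\times\Omega_0$. Then $P_1c=cP_2$ on $M$ for a gauge $c$ equal to $I$ on $\Omega_0$.*

No boundary condition, completeness or decay is assumed here.

### 2.3. Remarks

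**Remark 2.1.** The equations $\Delta u=b\cdot\nabla u$ with $b\in L^p$, $p<3$, and $\Delta u=vu$ with $v\in L^p$, $p<3/2$, can have nonzero compactly supported solutions [14]. Thus (1.2) is the threshold for unique continuation.

**Remark 2.2.** Continuing a mixed Green kernel from a cross by means of a negatively curved conformal metric is the method of [17], [18], [3], and Section 5 adapts it. The use of convexity of the distance for an $L^2$ estimate of the kernel comes from [3]. Adapting Carleman weights is an idea from unique continuation [10], [13], [22]. Coverings by sets of equal mass go back to [19].

The new step is Section 6. At frequency $\tau$, an $L^3$ coefficient exceeds what convexity controls by a factor $\tau^{1/2}$. We compensate for this by putting the large scales of the coefficient into the metric and its small scales into the weight.

**Remark 2.3.** The metric is smooth and given, and we prove no stability estimate. In dimension $d$ the correction of the weight would have size about $\tau^{d/2-1}$, whereas the proof needs $o(\tau)$. This is why we take $d=3$.

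## 3. Some local properties of solutions

Locally $v=\operatorname{div}e$ with $e\in L^3$. Replacing $(a,b,v)$ by $(a-e,b-e,0)$, we assume $v=0$ in local arguments. On small balls the $L^3$ norms of $a,b$ are small. The following facts then hold for both $P$ and $P^t$.

**(A)** On a ball $B$ of radius $r$, Caccioppoli's and Sobolev's inequalities give
$$\|\nabla u\|_{L^2(B)}+\|u\|_{L^6(B)}\lesssim r^{-1}\|u\|_{L^2(2B)}.$$
Iterating on nested balls shows that restriction of solutions from $L^2(2B)$ to $L^2(B)$ has uniformly bounded Hilbert–Schmidt norm. In particular, Green kernels are locally square integrable off the diagonal. For $3/2<s<3$, the operator $P:W_0^{1,s}\to W^{-1,s}$ is a small perturbation of $-\Delta$ on small balls. So solutions with $L^2$ sources lie in $W^{1,s}_{\rm loc}$ for all $s<3$, and gauges map solutions to solutions.

**(B)** By Lax–Milgram, there is a matrix solution $I+W_B$ on $B$ with $W_B\in H^1_0(B)$ and $\|\nabla W_B\|_2\lesssim\||a|+|b|\|_{L^2(B)}$. The mean of $|W_B|^6$ tends to zero with the radius. Hence a measurable row that annihilates all local solutions almost everywhere is zero.

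**(C)** If $F\in W^{1,1}_{\rm loc}$ and $|\nabla F|\le h|F|$ on a connected open set, with $h\in L^1_{\rm loc}$, then $F\equiv0$ or $F\ne0$ almost everywhere. To see this, apply Poincaré's inequality to $\log(t+|F|)$ and let $t\downarrow0$.

We also need a mollifier that commutes with the Laplacian. Call a metric *almost flat* if it is $C^4$-close to the Euclidean metric in normal coordinates on balls of radius $1000$. Let $S=s(\sqrt{-\Delta}/\tau)$, where $s$ is even, $s(0)=1$ and $\hat s\in C_c^\infty(-1,1)$. By finite speed of propagation, $S$ and $(1-S)\Delta^{-1}$ enlarge supports by at most $1/\tau$. Thus they are defined locally.

Suppose that the metric is almost flat and
$$\Delta u=-\operatorname{div}(au)+b\cdot\nabla u+qu,\qquad |q|\lesssim\kappa+|a|+|b|,\tag{3.1}$$
where $\kappa\lesssim1$ varies by a bounded factor on unit balls. Let $\varepsilon$ be small, and let $\nu\ge\varepsilon^{-3}(|a|+|b|)^3dV$ be a measure of mass at most one. Put
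$$m_k(x)=\tau\,\nu(B(x,k/\tau))^{1/3}.$$
Estimate the right side of (3.1), cut off near $B=B(x,1/\tau)$, in the norm $\|(\tau^2-\Delta)^{-1/2}\cdot\|_2$. By (A) and the spectral theorem,
$$\|S\Delta u\|_{L^2(B)}+\tau\|\nabla(u-Su)\|_{L^2(B)}+\tau^2\|u-Su\|_{L^2(B)}\lesssim(\varepsilon\tau m_{10}+\kappa)(x)\|u\|_{L^2(10B)}.\tag{3.2}$$

On a product we define $S$ using $\Delta_x+\Delta_y$. It commutes with both Laplacians. If (3.1) holds in each variable, then (3.2) holds with either Laplacian in the first term and with $m_k=m_k(x)+m_k(y)$.

## 4. Carleman weights adapted to the coefficients

Write $\operatorname{tr}_\Pi$ for the trace on a two-plane $\Pi$. Implicit constants in the next two lemmas do not depend on $\Lambda$ or $\tau$.

**Lemma 4.1.** *Let the metric be almost flat and let $\nu$ have mass at most one. Let $\sigma$ be smooth, with $0<\sigma\lesssim1$, $|\nabla\sigma|\lesssim\sigma$ and $\nu(B(x,10))\lesssim\sigma(x)$. For $\Lambda\ge1$ and $\tau\ge\tau_0(\Lambda)$ there are smooth functions $\varphi,\omega$ such that*
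$$|\varphi|\lesssim\tau^{3/4},\quad|\nabla\varphi|\lesssim\min(\tau/\Lambda,\ \omega,\ \tau^{3/8}\omega^{1/2}),\quad|\nabla^k\varphi|\lesssim\omega(\tau/\Lambda)^{k-2}\ \ (k=2,3,4),\tag{4.1}$$
$$\tau\sigma\le\omega\lesssim\min(\tau^2/\Lambda,\tau^3\sigma),\quad|\nabla\omega|\lesssim\omega\tau/\Lambda,\quad\operatorname{tr}_\Pi\nabla^2\varphi\ge c_0(\omega-\tau\sigma)-C\tau^{3/4}\sigma,\tag{4.2}$$
$$\omega(x)\gtrsim R^{-2}\nu(B(x,R))^{2/3}\quad\text{if }\ \Lambda/\tau\le R\le1\ \text{ and }\ \nu(B(x,R))\ge\tau^{-3/2}.\tag{4.3}$$

*Proof.* First restrict $\nu$ to a normal coordinate ball of radius 4, and call its mass $\nu_0$. Let $\ell_0\approx\Lambda/\tau$ be dyadic. Consider the dyadic cubes $Q$ with side $\ell_Q\in[\ell_0,2]$ and $\nu(3Q)\ge\tau^{-3/2}$. Sort them into families $\mathcal F_t$, with $t\lesssim1/\ell_0$ dyadic, by the condition $t\le\nu(3Q)^{1/3}/\ell_Q<2t$.

Put $H_t=\sum_{\mathcal F_t}\ell_Q^{7/4}$. Summing within each generation and then over generations gives
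$$H_t\lesssim t^{-3}\ell_0^{-5/4},\qquad\sum_tt^2H_t\lesssim\sum_Q\nu(3Q)^{2/3}\ell_Q^{-1/4}\lesssim\tau^{3/4}\nu_0.\tag{4.4}$$
Replace $\mathcal F_t$ by a cover $\mathcal F_t'$ of its union, by dyadic cubes with sides in $[\ell_0,2]$, that minimizes $\sum\ell_Q^{7/4}$. By minimality, the cubes inside a dyadic cube of side $R\le 2$ contribute at most $R^{7/4}$. Let $z_Q$ be the centre of $Q$, and set
$$\varphi_0=\sum_t\sum_{\mathcal F'_t}t^2\ell_Q^{7/4}(|x-z_Q|^2+\ell_Q^2)^{1/8},\qquad
\omega_0=\sum_t\sum_{\mathcal F'_t}t^2\ell_Q^{7/4}(|x-z_Q|^2+\ell_Q^2)^{-7/8}.$$
Differentiation gives $\operatorname{tr}_\Pi\nabla^2\varphi_0\gtrsim\omega_0$, $|\nabla^k\varphi_0|\lesssim\omega_0\ell_0^{2-k}$ and $|\nabla\omega_0|\lesssim\omega_0/\ell_0$.

On $|x|\le20$ we have $\varphi_0\lesssim\tau^{3/4}\nu_0$, $\omega_0\lesssim\tau^3\nu_0$, $|\nabla\varphi_0|\lesssim\omega_0$ and $|\nabla\varphi_0|^2\lesssim\varphi_0\omega_0$. Also, summing over dyadic $R$,
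$$|\nabla\varphi_0|+\ell_0\omega_0\lesssim\sum_tt^2\sum_R\min(R^{7/4},H_t)R^{-3/4}\lesssim\sum_tt^2H_t^{4/7}\lesssim1/\ell_0 .$$
The small Christoffel symbols do not affect these bounds.

Cut off $\varphi_0$ and $\omega_0$ between radii 15 and 20, where they and their derivatives are $O(\tau^{3/4}\nu_0)$. Sum over a cover by unit balls with bounded overlap. Take for $\varphi$ the sum of the $\varphi_0$, and for $\omega$ the sum of the $\omega_0$ plus $\tau\sigma$. For (4.3), use a cube containing $x$ with side comparable to $R$. ∎

Put $\Delta^\Phi=e^\Phi\Delta e^{-\Phi}$.

**Lemma 4.2.** *Let $p=\nabla\Phi$ satisfy $|p|\approx\tau$ and $|\nabla p|\lesssim\tau^2/\Lambda$. Let $H$ be a real symmetric tensor with $|H|\lesssim\omega$ and $|\nabla H|+|\nabla\omega|\lesssim\omega\tau/\Lambda$. Suppose that $\operatorname{tr}_\Pi H\ge c_0\omega$ whenever $p\in\Pi$. For large $\Lambda$ and compactly supported $u$,*
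$$\int\omega(|\nabla u|^2+\tau^2|u|^2)\le C\int\big(H(\nabla u,\nabla\bar u)+H(p,p)|u|^2\big)+C\tau^{-2}\int\omega|\Delta^\Phi u|^2 .$$

*Proof.* Let $\hat p=p/|p|$ and $f=H(\hat p,\hat p)-c_0\omega/2$. Then
$$H(\xi,\bar\xi)+f|\xi|^2\ge\tfrac{c_0}4\omega|\xi|^2-C\omega|\hat p\cdot\xi|^2,\qquad H(p,p)-f|p|^2=\tfrac{c_0}2\omega|p|^2.$$
Let $\mathcal G$ be the left side of the assertion. Pair $\Delta^\Phi u$ with $fu$ and with $\tau^{-2}\omega\,p\cdot\nabla u$, take real parts and integrate by parts. This gives
$$\Big|\int f(|\nabla u|^2-|p|^2|u|^2)\Big|+\int\omega|\hat p\cdot\nabla u|^2\lesssim\mathcal G/\Lambda+\mathcal G^{1/2}\tau^{-1}\|\omega^{1/2}\Delta^\Phi u\|_2.$$
Combining these inequalities proves the lemma. ∎

Call $\phi$ *pseudoconvex* if $\nabla\phi\neq0$ and $\operatorname{tr}_\Pi\nabla^2\phi>0$ on planes containing $\nabla\phi$. This property is conformally invariant. It holds locally for $e^{\lambda f}$ if $\nabla f\ne0$ and $\lambda$ is large.

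**Lemma 4.3.** *Let $\phi$ be pseudoconvex at $x_0$. Let $\chi$ be a cutoff supported sufficiently near $x_0$, and let $Z$ be a neighbourhood of $\operatorname{supp}\nabla\chi$. For solutions of $Pu=0$ and large $\tau$,*
$$\|e^{\tau\phi}u\|_{L^2(\chi=1)}\le e^{C\tau^{3/4}}\|e^{\tau\phi}u\|_{L^2(Z)}.$$

*Proof.* Rescale to an almost flat metric. Use Lemma 4.1 with $\sigma=1$, and put $\Phi=\tau\phi+\varphi$. The commutator of the symmetric and antisymmetric parts of $\Delta^\Phi$ gives
$$\|\Delta^\Phi w\|^2\ge\int4\nabla^2\Phi(\nabla w,\nabla\bar w)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)|w|^2 .$$
For large $\Lambda$, Lemma 4.2 yields $\tau\|\omega^{1/2}w\|\lesssim\|\Delta^\Phi w\|$. Apply this to $w=e^\Phi\chi Su$. By (4.3) and $\omega\ge\tau$, we have $m_{20}^2\lesssim\omega$. So the errors (3.2) on $\{\chi=1\}$ are absorbed if $\varepsilon$ is small. The neighbourhood of $x_0$ is chosen last, so that $\nu$ has mass at most one. ∎

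We record the resulting interpolation inequalities. Use a pseudoconvex function as the coordinate $x_1$, with $x_0=0$. Take $\phi=x_1-\gamma|x|^2$ with $\gamma$ small. In a small ball $B$ of radius $r$, and for $\eta_1,\eta_2,\eta_3\ll\gamma r^2$, put
$$X=B\cap\{x_1>-\eta_1\},\quad X_0=B\cap\{x_1>\eta_2\},\quad X'=B\cap\{\phi>-\eta_3\}.$$
Cut off near $\partial(X\setminus X_0)$ and optimize in $\tau$. This gives
$$\|u\|_{L^2(X')}\lesssim\|u\|_{L^2(X_0)}^{\varsigma}\|u\|_{L^2(X)}^{1-\varsigma}\tag{4.5}$$
for any $\varsigma<(\eta_1+\gamma\eta_1^2)/(\eta_1+\eta_2+\gamma\eta_1^2-\gamma\eta_2^2)$, provided $\eta_3$ is small enough. In particular:

1. If $\eta_1$ is just below $\eta_2$, we can take $\varsigma>1/2$.
2. If $\eta_2\ll\eta_1$, we can take $\varsigma$ close to 1.
3. By the usual chain argument, (4.5) holds with some $\varsigma>0$ for every connected $X$, every nonempty open $X_0\subset X$ and every $X'\Subset X$. This includes unique continuation.

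## 5. The mixed Green kernel

Sections 5–7 prove the following statement.

**Proposition 5.1.** *Let $U$ be a coordinate ball and $p\in\partial U$. Suppose that $P_1c=cP_2$ on $U$, and that $G_1(x,y)c(y)=c(x)G_2(x,y)$ on $U\times U$. Then near $p$ there is a gauge relating $P_1,P_2$ that agrees with $c$ on a nonempty open set.*

A *mixed solution* is a matrix function $K(x,y)\in H^1_{\rm loc}$ that solves $P_1K=0$ in $x$ and $P_2^tK=0$ in $y$.

**Lemma 5.1.** *Let $X,Y$ be connected, and let $K$ be a square integrable mixed solution on $(X_0\times Y)\cup(X\times Y_0)$. Suppose that (4.5) holds in the two variables with exponents $\varsigma+\varsigma'>1$. Then $K$ extends to a mixed solution on $X'\times Y'$.*

*Proof.* Let $R$ be restriction to $X_0$ on the Hilbert space of $L^2$ solutions in $X$. Let $E_i$ be the spectral projection of $R^*R$ for $(4^{-i-1},4^{-i}]$. Define
$$K_i=E_i(R^*R)^{-1}R^*(K|_{X_0\times Y}).$$
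This is a mixed solution on $X\times Y$, equal to $E_iK$ on $X\times Y_0$. Its norms on $X\times Y$, $X_0\times Y$, $X\times Y_0$ and $X_0\times Y_0$ are $O(2^i)$, $O(1)$, $O(1)$ and $O(2^{-i})$. By (4.5) in each variable, its norm on $X'\times Y'$ is $O(2^{i(1-\varsigma-\varsigma')})$. The sum $\sum K_i$ equals $K$ on the cross, by unique continuation. ∎

Case 1 of (4.5) now gives a local extension principle:

**(E)** *Let $\phi_1,\phi_2$ vanish and be pseudoconvex at $x_0,y_0$, respectively. Then a mixed solution given on $\{\phi_1(x)+\phi_2(y)>0\}$ near $(x_0,y_0)$ extends through that point.*

**Normalization.** Dilate normal coordinates at $p$, and invert in a ball tangent to $\partial U$ from inside. Conformal changes of $g$, with the usual rescaling of solutions, preserve all hypotheses. We may therefore assume the following.

- The metric is defined on $\mathbb R^3$, is $C^2$-close to the Euclidean one, and equals it outside a compact set.
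- $|p|=1$, and $U=O\setminus\Sigma$, where $O$ is a small ball about $p$ and $\Sigma=\overline B(p/2,1/2)$.
- The coefficients are extended by zero outside $O$, and $\nu=\varepsilon^{-3}\sum_j(|a_j|+|b_j|)^3dV$ has mass at most $\delta$.

The small constants $\varepsilon$ and then $\delta$ are fixed in Section 6. Put $\theta=|x|^2$, and let $G$ be the inverse of the extended $P_1$ on $\dot H^1(\mathbb R^3)$. Between balls of radius $r$ its $L^2$ operator norm is $O(r^2)$. Hence (A) gives, locally in $y$,
$$\big\|\,\|G(\cdot,y)\|_{L^2(r<|x-y|<4r)}\big\|_{L^6_y}\lesssim r^{1/2}.\tag{5.1}$$

**Lemma 5.2.** *There are a ball $O_3$ about $p$ and a number $\vartheta_0<1$ with $\Sigma\cap\{\theta\ge\vartheta_0\}\subset O_3$, and a mixed solution $K$ on $\{y\in O_3,\ \theta(y)>\vartheta_0,\ x\ne y\}$, such that $K=Gc$ for $y\notin\Sigma$.*

*Proof.* On $O\times O$, off the diagonal, put $K=G_1c$ for $y\in U$ and $K=cG_2$ for $x\in U$. Let $X'\Subset O\setminus\{p\}$ be an annulus centred at $p$. Lemma 5.1, with cases 2 and 3 of (4.5), extends $K$ to $X'\times O_3$ for a small ball $O_3$. The extension agrees with the original definition because $X'\cap U$ and $O_3\cap U$ are connected.

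Choose $\vartheta_2<\vartheta_1<1$ with $\Sigma\cap\{\theta\ge\vartheta_2\}\subset O_3$. The same argument, with the variables exchanged, extends $K$ to $x$ near $p$ and $y$ near $\Sigma\cap\{\vartheta_2\le\theta\le\vartheta_1\}$. For these $y$, the remaining singular set in $x$ lies in $\{\theta\le\vartheta_0\}$ for some $\vartheta_0\in[\vartheta_1,1)$.

Let $\chi(x)$ pass from 1 to 0 across $X'$. Replace $K$ by $\chi K-G[P_1,\chi]K$. It is now defined for all large $x$, and it equals $Gc$ for $y\notin\Sigma$.

The sectional curvature of $e^{2\psi}g$ is
$$e^{-2\psi}\big(\operatorname{sec}_g(\Pi)-\operatorname{tr}_\Pi\nabla^2\psi-|\nabla_{\Pi^\perp}\psi|^2\big).\tag{5.2}$$
So $e^{2A\theta}g$ is complete and negatively curved for $A\ge1$. Let $d_A$ be its distance.

For $x_0\neq y_0$, take a surface orthogonal to the joining geodesic at its midpoint, with zero second fundamental form there. Let $\phi$ be the signed distance to it, positive at $x_0$. Then $d_A(x,y)\ge\phi(x)-\phi(y)$ near $(x_0,y_0)$, with equality at that point. By the Riccati equation, $\phi$ is pseudoconvex at $x_0$ and $-\phi$ is pseudoconvex at $y_0$. Thus (E) extends mixed solutions from $\{d_A>t\}$ across $\{d_A=t\}$.

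Consider $y\in O_3\cap\{\theta>\vartheta_2\}$. Let $t_A\lesssim e^{A\vartheta_0}$ be the $d_A$-diameter of $\{\theta\le\vartheta_0\}$. For large $t$, the kernel is defined on $\{d_A>t\}$. For $y$ outside the compact set $\Sigma\cap\{\theta\ge\vartheta_1\}$, it is defined on $\{d_A>t_A\}$. The slices $\{x:d_A(x,y)>t\}$ are connected, so extensions are unique. By compactness and (E), we can therefore lower $t$ to $t_A$. If $\theta(y)>\vartheta_0$, the ball $\{d_A(\cdot,y)\le t_A\}$ shrinks to $y$ as $A\to\infty$. ∎

## 6. A polynomial bound near the diagonal

Fix balls $O_1\Subset O_2\Subset O_3$ containing $\Sigma\cap\{\theta\ge\vartheta_0\}$. For $\vartheta>\vartheta_0$, let $\mathcal M(\vartheta,r)$ be the $L^2$ norm of $K$ on
$$\{y\in O_2,\ \theta(y)>\vartheta,\ r<d_g(x,y)<1\}.$$
So far we know only that it is finite.

**Proposition 6.1.** *For each $\vartheta>\vartheta_0$ there are $C,N$ with $\mathcal M(\vartheta,r)\le Cr^{-N}$.*

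It suffices to prove that, for large $A$,
$$\mathcal M(\vartheta+\eta,e^{-A\eta/2})\le e^{CA}(1+\mathcal M(\vartheta,r_0)),\qquad e^{-A}\le r_0\le A^{-3},\quad0<\eta<1.\tag{6.1}$$
Indeed, iterate (6.1) with $r_0=2^{-j}$, $A=j^4$, $\eta=j^{-2}$, starting from a large $j$. This gives $\mathcal M(\vartheta,r)\le\exp(C\log^5(1/r))$ for every $\vartheta>\vartheta_0$ and small $r$. One more application, with $r_0=A^{-3}$ and $\eta$ fixed, proves the proposition.

### 6.1. A metric adapted to the coefficients

From now on $\tau\in\{2^{8j}:j\ge1\}$ and $A\ge1/\delta$. Whenever $\nu(\mathbb R^3)>\tau^{-3/2}$, use Besicovitch's theorem to cover $\operatorname{supp}\nu$, with bounded overlap, by balls $B_i^\tau=B(z_i^\tau,R_i^\tau)$ of mass exactly $\tau^{-3/2}$. There are $O(\delta\tau^{3/2})$ of them. Define a measure on pairs $(z,R)$ by
$$\mu=\nu\otimes\delta_{R=0}+\sum_\tau\tau^{-2}\sum_i\delta_{(z_i^\tau,R_i^\tau)}.$$
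Its mass is $O(\delta)$.

For $t\in\mathbb R$, let $\varrho=\varrho_t(y)$ be the unique solution of
$$\log\varrho+A\theta(y)+\int\log(d_g(y,z)+R+\varrho)\,d\mu=t.\tag{6.2}$$
Differentiating (6.2) shows that $\partial_t\log\varrho\in[1-C\delta,1]$, and that $\bar\varrho=\min(\varrho,A^{-2})$ has Lipschitz constant $O(\delta)$ on $|y|\le2$.

Write $r=d_g(y,z)$ and $\lambda=R+\bar\varrho(z)$. On $\{\varrho<A^{-2}\}$ define
$$\psi_t=A\theta-t+\int\log\big(\lambda+\sqrt{r^2+\lambda^2}\big)\,d\mu,\qquad g_t=e^{2\psi_t}g,$$
$$\sigma=e^{-2\psi_t}\Big(A+\int\frac{\lambda\,d\mu}{(r^2+\lambda^2)^{3/2}}\Big),\qquad\kappa=\varrho^2\Big(A^2+\int\frac{d\mu}{(r+\lambda)^2}\Big).$$
Since $r+\lambda\approx r+R+\varrho(y)$, we have $e^{-\psi_t}=\varrho\,e^{O(\delta)}$. Also $\varrho^2|\nabla\psi_t|^2+\varrho^k|\nabla^k\psi_t|\lesssim\kappa\lesssim\delta$ for each fixed $k\ge2$. So $g_t$ is almost flat.

The function $F(r)=\log(\lambda+\sqrt{r^2+\lambda^2})$ satisfies
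$$2F'/r\ge F''+F'/r=\lambda(r^2+\lambda^2)^{-3/2}.$$
Since $\nabla^2(r^2/2)=g+O(r^2)$, this and (5.2) give
$$\operatorname{sec}_{g_t}\le-\sigma,\qquad\Delta_g\psi_t\ge0.\tag{6.3}$$

We also need
$$\kappa^2\lesssim\delta\sigma,\qquad\varrho^2|\nabla(\psi_t-\psi_{t+1})|^2\lesssim\sigma.\tag{6.4}$$
For $r\le1/A$, subtracting (6.2) at $y$ and at $z$ gives $\bar\varrho(z)\gtrsim\varrho(y)/(1+r/\varrho(y))$. Hence $\varrho^4(r+\lambda)^{-4}\lesssim\varrho^2\lambda(r+\lambda)^{-3}$. The rest of $\kappa$ is $O(A^2\varrho^2)$, whose square is $O(\sigma/A)$. Cauchy–Schwarz proves the first bound. The second follows in the same way from $|\nabla(\psi_t-\psi_{t+1})|\lesssim\int\lambda(r+\lambda)^{-2}d\mu$.

We now use the metric $g_t$ and its distance $d$, and replace $K$ by $e^{-(\psi_t(x)+\psi_t(y))/2}K$. It satisfies (3.1) in each variable with the same $\nu$, because the $L^3$ norm of a one-form is conformally invariant. The first term of $\mu$ ensures $\nu(B(x,10))\lesssim\sigma(x)$. Let $\varphi,\omega$ be given by Lemma 4.1. On the product, $\omega$ means $\omega(x)+\omega(y)$.

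### 6.2. Two estimates on the product

Let $u$ be compactly supported in $\{1<d<300,\ \varrho(y)\le100A^{-3}\}$. Let $\mathcal Du$ be the sum of $\nabla_yu$ and the parallel transport of $\nabla_xu$ from $x$ to $y$. Note that $\mathcal Dd=0$.

**Lemma 6.1.** *For fixed $\Lambda$, we have $\|m_{60}u\|^2\lesssim\tau^{-1}\|\mathcal Du\|^2+\|\omega^{1/2}u\|^2$.*

*Proof.* By symmetry it is enough to treat $m=m_{60}(y)$. Put $f(y)=\|u(\cdot,y)\|_2$. A radially parallel unit field has divergence $O(\kappa)$, so $|\nabla f|\lesssim\|\mathcal Du(\cdot,y)\|_2+\kappa f$.

Return to the metric $g$ and set $F=e^{\psi_t/2}f$. Since $\Delta_g\psi_t\ge0$,
$$\int|\nabla f|^2_{g_t}dV_{g_t}=\int|\nabla F-\tfrac12F\nabla\psi_t|^2dV_g\ge\int|\nabla F|^2dV_g.$$
So it suffices to prove
$$\int\varrho^{-2}m^2F^2\lesssim\tau^{-1}\int|\nabla F|^2+\int\varrho^{-2}\omega F^2 .\tag{6.5}$$
If $\nu(\mathbb R^3)\le\tau^{-3/2}$, then $\|m/\varrho\|_3\lesssim\tau^{-1/2}$ by Fubini, and Sobolev's inequality gives (6.5). Otherwise we use the balls $B_i=B_i^\tau$.

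Suppose that the ball defining $m(y)$ meets some $B_i$ with $R_i\le\varrho(y)/\tau$. Then $m(y)^2\lesssim\omega(y)$ by (4.3). At all other points, $m^2\le\sum m_{(i)}^2$. Here $m_{(i)}$ is formed from $\nu|_{B_i}$, and only balls with $R_i\gtrsim\varrho/\tau$ are retained.

Each $m_{(i)}$ is needed only on $B_i^+=\{|y-z_i|<R_i+C\bar\varrho(y)/\tau\}$. These sets are uniformly bi-Lipschitz to balls of radius $R_i$. They have bounded overlap: if $y\in B_i^+$, then $B_i$ occupies a fixed proportion of $B(y,C'\varrho(y)/\tau)$. Sobolev's inequality gives
$$\int_{B_i^+}\varrho^{-2}m_{(i)}^2F^2\lesssim\tau^{-1}\int_{B_i^+}\big(|\nabla F|^2+R_i^{-2}F^2\big).$$
Finally, $\tau^{-1}R_i^{-2}\lesssim\varrho^{-2}\omega$ on $B_i^+\cap\operatorname{supp}F$. Where $R_i\ll\varrho$, this is (4.3). Where $R_i\gtrsim\varrho$, it follows from $\omega\ge\tau\sigma$ and the atom of $\mu$ at $(z_i,R_i)$. Summing proves (6.5). ∎

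**Lemma 6.2.** *Let $\Phi=h(d)+\varphi(x)+\varphi(y)$, with $h'\approx\tau$ and $|h''|\lesssim\tau^{9/8}$. For large $\Lambda$, small $\delta$ and large $\tau$,*
$$\tau\|\mathcal Du\|^2+\tau^2\|\omega^{1/2}u\|^2\lesssim\|(\Delta_x^\Phi-\Delta_y^\Phi)u\|^2+\tau^{-2}\big(\|\omega^{1/2}\Delta_x^\Phi u\|^2+\|\omega^{1/2}\Delta_y^\Phi u\|^2\big).$$

*Proof.* Put $L=\Delta_x-\Delta_y$, $J=\operatorname{diag}(1,-1)$, $X=J\nabla d$ and $\tilde\varphi=\varphi(x)+\varphi(y)$. Then $Xd=0$, $\nabla^2d(X,\cdot)=0$ and $|Ld|\lesssim\kappa$. The component of $\mathcal Du$ along the joining geodesic is $Xu$. The second variation formula and (6.3) control the normal components:
$$\nabla^2d(J\nabla u,J\nabla\bar u)\gtrsim|(\mathcal Du)^\perp|^2+\sigma\big(|\nabla_x^\perp u|^2+|\nabla_y^\perp u|^2\big).\tag{6.6}$$

Write $e^\Phi Le^{-\Phi}=L_s+L_a$, where
$$L_s=L+V,\qquad V=\langle J\nabla\Phi,\nabla\Phi\rangle=O(\tau\omega),\qquad L_a=-2J\nabla\Phi\cdot\nabla-L\Phi.$$
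Then $\|(L_s+L_a)u\|^2$ equals $\|L_su\|^2+\|L_au\|^2$ plus
$$\int4\nabla^2\Phi(J\nabla u,J\nabla\bar u)+\big(4\nabla^2\Phi(J\nabla\Phi,J\nabla\Phi)-L^2\Phi\big)|u|^2.\tag{6.7}$$
Let $\mathcal G$ be $\int\omega(x)(|\nabla_xu|^2+\tau^2|u|^2)$ plus the same expression in $y$.

Consider first the part $h'\nabla^2d+\nabla^2\tilde\varphi$ of $\nabla^2\Phi$. Use (6.6) and $\nabla^2d\ge0$. Then apply Lemma 4.2 in each variable with
$$H=\nabla^2\varphi+c_0\tau\sigma\,(g_t-\nabla d\otimes\nabla d).$$
By (4.2), $\operatorname{tr}_\Pi H\gtrsim\omega$. The second summand of $H$ contributes only $O(\tau^2\omega/\Lambda^2)$ to $H(p,p)$. So this part of (6.7) controls $\tau\|(\mathcal Du)^\perp\|^2+\mathcal G$, up to the last two terms in the statement.

Four error terms remain.

- By (4.1), $|h''||X\tilde\varphi|^2\lesssim\tau^{15/8}\omega$.
- By (4.1), $|L^2\tilde\varphi|\lesssim\tau^2\omega/\Lambda^2$.
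- Solving for $h'Xu$ in the definition of $L_au$ gives $\tau^{9/8}\|Xu\|^2\lesssim\tau^{-7/8}\|L_au\|^2+\tau^{-1/8}\mathcal G$. This controls $h''|Xu|^2$ and the missing component of $\mathcal Du$.
- We have $\int(L^2h(d))|u|^2=\int h'(Ld)\,L|u|^2$, and
$$L|u|^2=2\operatorname{Re}\bar u(L_su-Vu)+O(|\mathcal Du||\nabla u|).$$
By (6.4), this term is $O(\delta^{1/2})\big(\|L_su\|^2+\tau\|\mathcal Du\|^2+\mathcal G\big)$.

All four are absorbed. ∎

### 6.3. Proof of (6.1)

Let $t\ge t_0=\log r_0+A\vartheta+C_0$, and put
$$W_t=\{y\in O_1:\ \theta>\vartheta,\ \varrho_t\le10r_0\}.$$
For large $C_0$, (6.2) shows that $\theta\ge\vartheta+2/A$ and $\varrho_t\ge e^{-CA}$ on $W_t$. It also shows that $W_t$ is empty for $t\ge CA$. For an interval $I$, define
$$E_t(I)=\int_{y\in W_t,\ d\in I}\big(|\mathcal DK|^2+\sigma|K|^2\big).$$
Near $W_t$, the part of this integral where $\varrho_t\ge2r_0$ or $y\notin O_1$ is at most
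$$\mathcal B=e^{CA}(1+\mathcal M(\vartheta,r_0))^2,$$
by (A) and (5.1). We use $\mathcal B$ for all errors due to localization in $y$.

*Step 1: an inequality between three levels.* Put $F(s)=\mathcal B+E_t((s,200))$. We claim that for large $\tau$, $\eta=\tau^{-1/8}$ and $3/2\le s\le101$,
$$F(s)\le e^{5\tau\eta}F(s+\eta)+e^{-2999\tau\eta}F(s-2\eta).\tag{6.8}$$
Choose $h$ as in Lemma 6.2 with $h(s)=0$, $h'=\tau$ on $[s,\infty)$, and $h'=3000\tau$ below $s-\eta/2$. Let $\chi=\chi_0(y)\chi_1(d)$, where $\chi_0=1$ near $W_t$. The function $\chi_1$ rises in the middle third of $(s-2\eta,s-\eta)$ and falls in the middle third of $(s+\eta,s+2\eta)$.

Apply Lemmas 6.1 and 6.2 to $u=e^\Phi\chi SK$. By (3.2),
$$\tau\|\mathcal Du\|^2+\tau^2\|(m_{60}+\omega^{1/2})u\|^2\lesssim\|(\varepsilon\tau m_{20}+\kappa)e^\Phi K\|^2_{L^2(\chi=1)}+\mathcal E,\tag{6.9}$$
where $\mathcal E$ collects the terms located within $C/\tau$ of $\operatorname{supp}\nabla\chi$.

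These terms involve only the quantities in $E_t$. Indeed, $[L,\chi_1]=\chi_1'(2X+Ld)$ and $(Ld)^2\lesssim\sigma$. The separate commutators with $\Delta_x$ and $\Delta_y$ carry the factor $\omega\lesssim\tau^3\sigma$. Terms containing $m_kK$ are bounded by Lemma 6.1 applied to a cutoff of $K$. Thus
$$\mathcal E\le e^{C\tau^{3/4}}\big(e^{4\tau\eta}F(s+\eta)+e^{-3000\tau\eta}F(s-2\eta)\big).$$

To replace $K$ by $SK$ in (6.9), use (3.2). With the weight $\omega^{1/2}$, the error is absorbed at once. With the weight $m_{20}$, apply (3.2) twice. The error then has weight $O(\tau^{-2}m_{60}^3+\kappa)$.

This weight is $O(\omega^{1/2})$. If $m_{60}(x)^2\ge\tau$, this follows from (4.3). Otherwise $\tau^{-4}m_{60}(x)^6\le\tau^{1/2}\nu(B(x,1))\lesssim\tau\sigma$. Hence
$$\|(m_{20}+\omega^{1/2})e^\Phi K\|^2_{L^2(\chi=1)}\lesssim\|(m_{60}+\omega^{1/2})u\|^2+\mathcal E.$$

With $\Lambda$ fixed, choose $\varepsilon$ small enough to absorb the first term on the right of (6.9). Another use of (3.2) bounds $e^\Phi\mathcal D(K-SK)$. Since $|\varphi|\lesssim\tau^{3/4}\ll\tau\eta$, we obtain (6.8).

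*Step 2: fast growth is impossible.* Write $\eta=2^{-j}$, so that $\tau\eta=2^{7j}$. Fix a large $j_0$, independent of $A$ and $t$. Suppose that for $j=j_0$ and some $s\in[2,100]$,
$$F(s)>2\exp(5\cdot2^{7j})F(s+2^{-j}).\tag{6.10}$$
Then (6.8) gives $F(s-2^{1-j})\ge\frac12\exp(2999\cdot2^{7j})F(s)$. Divide $[s-2^{1-j},s]$ into four equal intervals. Since $2999>4\cdot5\cdot2^7$, the left endpoint $s'$ of one of them satisfies (6.10) with $j+1$ in place of $j$. Moreover $F(s')\ge2F(s)$.

Repeating this makes $F$ unbounded on $[3/2,100]$. But $F(1)<\infty$ by Lemma 5.2. So (6.10) fails for $j=j_0$, and consequently $F(2)\le CF(100)$.

*Step 3: change of scale.* The distances of $g_t$ and $g_{t+1}$ have ratio between 2 and 4. By (6.4), changing the metric changes $\mathcal DK$ by a bounded factor and an error $O(\sigma^{1/2})(|\nabla K|+|K|)$. Using (A), we obtain
$$E_t((2,200))\le C\big(\mathcal B+E_{t+1}((2,200))\big).$$
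After $O(A)$ steps, $E_t((2,200))\le e^{CA}\mathcal B$ for all $t\ge t_0$.

By (6.2), $3\varrho_{t_0}\le e^{-A\eta/2}$ where $\theta>\vartheta+\eta$, with $\eta$ now as in (6.1). Also $\sigma\ge e^{-CA}$. Summing over $t=t_0,t_0+1,\dots$ proves (6.1). ∎

## 7. Proof of Proposition 5.1

Dilate about $p$ and write $B_\rho=B(p,\rho)$. The exponent in Proposition 6.1 does not change. We may assume that on $B_{100}$ the metric is $\delta$-close to the Euclidean one in $C^4$, and the coefficients have $L^3$ norm at most $\delta$. This new $\delta$ may depend on that exponent. Fix a ball $U'\Subset U\cap B_1$ of radius $1/8$.

Put $w(y,s)=K(\exp_ys,y)$, and define
$$k_j(y)=2^{j/2}\|w(y,\cdot)\|_{L^2(2^{-j-1}<|s|<2^{1-j})},\qquad
\varepsilon_j(y)=\sum_i\||a_i|+|b_i|\|_{L^3(B(y,2^{3-j}))}+\delta2^{-j}.$$
Then $\varepsilon_j\lesssim\delta$ and $\|2^j\varepsilon_j\|_{L^3(B_3)}\lesssim\delta$. Proposition 6.1, (A) and (5.1) give, for an integer $N\ge1$,
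$$\|k_j\|_{L^6(B_3)}\lesssim2^{Nj},\qquad\|k_j\|_{L^2(U')}\lesssim1.\tag{7.1}$$
The second bound holds also on a neighbourhood of $\overline{U'}$.

Let $\nabla$ be the covariant derivative in $y$, with $s$ parallel transported. Differentiation in $y$ at fixed $x$ is $\nabla-(I+O(\delta|s|^2))\partial_s$. The equations become
$$\Delta_sw=f_1,\qquad(\nabla-\partial_s)^2w=f_2.\tag{7.2}$$
After rescaling a box of size $2^{-j}$ with $|s|\approx2^{-j}$ to unit size, the $H^{-1}$ norms of $f_1,f_2$ are $O(\varepsilon_j)\|w\|_{H^1}$. For $f_1$ this holds also at fixed $y$.

*Step 1: moments.* Let $\chi_j=\chi(2^j|s|)$, where $\chi=1$ on $[0,1/8]$ and $\chi=0$ beyond $1/4$. For complex null vectors $\zeta$, put
$$u_{l,j}(y,\zeta)=2^{lj}\int w\,\Delta_s\big(\chi_j(\zeta\cdot s)^l\big)\,ds.$$
The powers $(\zeta\cdot s)^l$ span the homogeneous harmonic polynomials of degree $l$. Let $\Theta_{ij}=\min(2^{-(N+1)(i-j)},2^{i-j})$.

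By (7.1), $k_j(y)=O(2^{(N+1/2)j})$ for almost every $y$. For such $y$ and $j\ge3$,
$$k_j\lesssim\sum_{l\le N}|u_{l,j}|+\sum_i\Theta_{ij}\varepsilon_ik_i+2^{-j}k_0,\qquad|u_{N+1,j}|\lesssim\sum_{i\ge j}\Theta_{ij}\varepsilon_ik_i.\tag{7.3}$$
For the first bound, cut off $w$ at $|s|\approx1$. Apply Green's formula with the Newton kernel minus $\chi_j$ times its Taylor polynomial of degree $N$ at $s=0$. For the second, use $\chi_j(\zeta\cdot s)^{N+1}$. Both test functions vanish to order $N+1$ at zero, so there is no contribution from that point.

Next subtract the equations (7.2) and test with $\Delta_s(\chi_j(\zeta\cdot s)^{l+1})$. Terms containing $\partial_s\chi_j$ are expressed through $f_1$. We get
$$2(l+1)\,\zeta\cdot\nabla u_{l,j}=-2^{-j}\Delta_yu_{l+1,j}+F_{l,j}.\tag{7.4}$$
Let $R_j$ be a mollifier in $y$ at scale $\gamma2^{-j}$, with $\gamma$ small. By Hölder's inequality,
$$\|R_jF_{l,j}\|_{L^2(B_\rho)}\le C_\gamma\delta\,Z_j,\qquad Z_j=\sum_i\Theta_{ij}\|k_i\|_{L^6(B_{\rho+C2^{-j}})},\qquad1\le\rho\le2.$$
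The same bound holds for the commutators of $R_j$ with the coefficients in (7.4). By (7.3), it holds also for $2^{-j}\Delta_yR_ju_{N+1,j}$.

*Step 2: the singularity is weaker than a dipole.* The null cone in $\mathbb C^3$ is irreducible and lies in no plane. So multiplication by $\zeta\cdot\xi$ is injective on its polynomials for every complex $\xi\ne0$.

By Smith's theorem [20], a homogeneous first order operator $\mathcal X$ with constant coefficients and injective complex symbol satisfies $\|u\|_{H^1}\lesssim\|\mathcal Xu\|_2+\|u\|_2$ on a ball, and its kernel consists of polynomials. Compactness, followed by a small perturbation of the metric, gives
$$\|u\|_{H^1(B_\rho)}\lesssim\|\zeta\cdot\nabla u\|_{L^2(B_\rho)}+\|u\|_{L^2(U')}.$$
Apply this to $\bar u_l=R_j^{N+1-l}u_{l,j}$ for $l=N,N-1,\dots,0$. The first term on the right of (7.4) is bounded by $C_\gamma\|\bar u_{l+1}\|_{H^1}$ when $l<N$. Hence $\|\bar u_l\|_{L^6(B_\rho)}\le C+C_\gamma\delta Z_j$.

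By (A), the $L^6$ norm of $k_j$ is controlled by that of the local $L^2$ means of $k_{j-1},k_j,k_{j+1}$ at scale $2^{-j}$. By Poincaré's inequality and (A), the corresponding means of $u_{l,j}-\bar u_l$ have $L^6$ norm $O(\gamma Z_j)$. So (7.3) gives
$$\|k_j\|_{L^6(B_\rho)}\le C+(C_N\gamma+C_\gamma\delta)Z_j.$$

For large $J$, put $Z(\rho)=\sup_i2^{-N(i-J)_+}\|k_i\|_{L^6(B_\rho)}$. Choose $\gamma$ and then $\delta$ small, and use (7.1) for $j\le J/(4N)$. Then
$$Z(\rho)\le C2^{J/4}+\tfrac12Z(\rho+C2^{-J/(4N)}),\qquad Z(2)\lesssim2^{NJ}.$$
Iterating $NJ$ times gives $\|k_J\|_{L^6(B_1)}\lesssim2^{J/4}$. Therefore (7.3) holds with $N=0$ for almost every $y\in B_1$.

*Step 3: the leading coefficient.* The first equation (7.2) gives $|u_{0,j+1}-u_{0,j}|\lesssim\sum_{|i-j|\le6}\varepsilon_ik_i$. Put $k_j^*=\sup_i2^{-3(i-j)_+/4}k_i$, which is finite. By (7.3) with $N=0$,
$$k_j^*\le C(k_0+k_1+k_2)+C\sum_{i<j}\varepsilon_ik_i^*+C\delta k_j^*.$$
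Gronwall's inequality gives $\sup_jk_j\lesssim(k_0+k_1+k_2)\exp(C\sum\varepsilon_i)$.

Let $H$ be the maximal function of $\delta^{-3}\sum_i(|a_i|+|b_i|)^3$, restricted to $B_{100}$. Then $\varepsilon_i\lesssim\delta\min(1,2^{-i}(1+H)^{1/3})$, so $\sum\varepsilon_i\lesssim\delta\log(2+H)$. As $H$ is in weak $L^1$, we conclude that
$$\sup_jk_j\in L^4(B_1).\tag{7.5}$$
In particular $c(y)=-\lim u_{0,j}(y)$ exists almost everywhere, and
$$2^{-j}w(y,2^{-j}s)\longrightarrow\frac{c(y)}{4\pi|s|}\quad\text{in }H^1_{\rm loc}(\mathbb R^3\setminus0).\tag{7.6}$$
Indeed, every limit is harmonic, is $O(1/|s|)$, and has the prescribed moment.

Test the difference of the equations (7.2) with $\phi(y)\Delta_s(\chi_js_k)$, and let $j\to\infty$. The terms with $s$-derivatives converge by (7.6) at Lebesgue points of the coefficients. They are uniformly integrable, by (7.5) and the $L^3$ bound on $2^j\varepsilon_j$. The term with $\nabla w\cdot a_2$ disappears because $2^{-j}\nabla u_{1,j}$ is bounded in $L^2_{\rm loc}$ and tends to zero in distributions. The remaining terms are $O(2^{-j})$. The limit is
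$$2\nabla c=\beta_1c-c\beta_2 .$$

*Step 4: $c$ relates the operators.* Let $u'$ be a local solution of $P_1^tu'=0$. For a cutoff $\chi$ equal to 1 near $y$, put
$$Tu'(y)=\int\nabla\chi\cdot(u'\nabla_xK-\nabla u'K-u'\beta_1K)\,dV(x).$$
This does not depend on $\chi$, and it solves $P_2^t(Tu')=0$. Shrinking $\chi$ and using (7.6) gives $Tu'=u'c$.

On $U$, the identity $K=Gc$ gives the same formula with the original gauge. By (B), the two functions $c$ agree on $U\cap B_1$.

By (2.1), $\log(1+|c|^2)\in W^{1,3}_{\rm loc}$. Exponential integrability shows that $c$ lies in every $L^s_{\rm loc}$, $s<\infty$, and hence in $W^{1,s}_{\rm loc}$ for $s<3$. By (C), $\det c\ne0$ almost everywhere. The same argument then applies to $c^{-1}$. So $c$ is a gauge.

Let $\mathcal V(u,u')=\mathcal Q_1(cu,u')-\mathcal Q_2(u,u'c)$. For $u\in C_c^\infty(B_1)$, it is continuous in $u'\in H^1$, and it vanishes when $u'$ is a local solution. Equation (2.1) says exactly that $\mathcal V(\phi u,u')=\mathcal V(u,\phi u')$ for smooth scalar $\phi$.

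Take a partition of unity $\phi_i$ at scale $r$, and the solutions $I+W_i$ of $P_1^t$ given by (B). Then $\sum\phi_iW_i$ is bounded in $H^1$ and tends to zero in $L^2$ as $r\to0$. Hence
$$\mathcal V(u,I)=\lim\sum_i\mathcal V(\phi_iu,I+W_i)=0.$$
Thus $\mathcal V=0$, that is, $P_1c=cP_2$ near $p$. ∎

## 8. Proofs of the results of Section 2

*Proof of Theorem 2.2.* Call a connected open set $U\supset\Omega_0$ *good* if it carries a gauge with $P_1c=cP_2$ and $c=I$ on $\Omega_0$. On a good set, unique continuation gives
$$G_1f=cG_2f\quad\text{for }f\in L^2_c(\Omega_0).\tag{8.1}$$
Unique continuation in the second variable then gives $G_1c=cG_2$ on $U\times U$.

Equation (8.1) determines $c$. To see this, let $B$ be a small ball, and suppose that $h\in L^2(B)$ annihilates all $G_2f$. Then $G_2^th$ vanishes on $\Omega_0$, and hence outside $\bar B$. So $h$ annihilates every solution defined near $\bar B$. These solutions can therefore be approximated by the $G_2f$, and (B) applies.

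It follows that the union $U$ of all good sets is good. If $U\ne M$, some coordinate ball in $U$ touches $\partial U$ at a point $p$. Proposition 5.1 gives a gauge near $p$. It satisfies (8.1) by unique continuation, so it agrees with $c$ on the whole overlap. This enlarges $U$, a contradiction. ∎

*Proof of Theorem 2.1.* Let $B$ be a finite union of small coordinate balls centred on $\Gamma$, with $\bar B\cap\partial D\subset\Gamma$. Put $\Omega=D\cup B$. If $\sin\alpha=0$, consider $\mathcal Q_j$ on $H^1_0(\Omega)$. Otherwise consider
$$\mathcal Q_j(u,u')-\cot\alpha\int_{\partial D\setminus B}u'u\quad\text{on }H^1(\Omega).$$
These problems are Fredholm of index zero.

Choose balls $\Omega_0,\Omega_1\Subset\Omega\setminus\bar D$ with disjoint closures. By unique continuation, the kernel and cokernel of the first problem restrict injectively to $\Omega_1$. So adding a finite rank operator supported in $\Omega_1\times\Omega_1$ makes that problem invertible. Add the same operator to the second problem.

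Suppose that $u_1$ solves the first problem with a source in $\Omega_0$. Then $[u_1|_D]_\alpha$ is supported in $\bar B\cap\partial D$. By hypothesis there is a solution $u_2$ of $P_2u_2=0$ in $D$ with the same Cauchy data on $\Gamma$ and with $[u_2]_\alpha=[u_1]_\alpha$ on $\partial D$. Replacing $u_1$ by $u_2$ in $D$ gives a solution of the second problem.

The reverse replacement and unique continuation show that the second problem has no kernel. Thus both problems have inverses, and $G_1f=G_2f$ on $\Omega\setminus\bar D$ for sources in $\Omega_0$.

Apply Theorem 2.2 on $\Omega\setminus\bar\Omega_1$. Since (8.1) determines $c$, we have $c=I$ outside $D$. By (2.1) and (C), enlarging $B$ extends the same gauge. Exhausting $\Gamma$ proves the theorem. ∎

*Proof of Corollary 2.1.* Here (2.1) reads $\nabla c=-i\mathcal A_1c+ic\mathcal A_2$. Hence $\nabla(c^*c-I)=i[c^*c-I,\mathcal A_2]$, and $c^*c=I$ by (C). It follows that $\nabla c\in L^3(D)$. The magnetic parts of the two forms now cancel, which leaves $v_1c=cv_2$. ∎

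*Proof of Corollary 2.2.* Brown [1] recovers the trace of a $W^{1,1}$ conductivity at almost every point of a Lipschitz boundary, using inputs supported arbitrarily near that point. So $\gamma_1=\gamma_2$ on $\Gamma$.

Multiplication of solutions by $\gamma_j^{1/2}$ gives (1.1) with $a_j=b_j=-f_j$ and $v_j=|f_j|^2$, where $f_j=\frac12\nabla\log\gamma_j$. Theorem 2.1 applies, and $c=1$ because $\beta_j=0$.

Extend $h=\frac12\log(\gamma_1/\gamma_2)$ by zero across $\Gamma$. Equality of the forms gives $\Delta h+(f_1+f_2)\cdot\nabla h=0$. By unique continuation, $h=0$. ∎
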